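# A short construction of the Euclidean $\Phi^4_3$ quantum field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the main theorem of Gubinelli and Hofmanová on the $\Phi^4_3$ measure. For every coupling and every mass, the renormalized lattice measures are tight. Their limit points are translation invariant, reflection positive and non-Gaussian, have Gaussian tails, and satisfy the Dyson–Schwinger equations. Gaussian domination bounds all Fourier modes of the field except the constant one. Given this bound, Itô's formula along stochastic localization and one Wick identity yield an estimate on the renormalized cube. That estimate controls the constant mode and identifies the cubic term in the limit. No singular SPDE theory, Besov calculus, cluster expansion or skeleton inequality is used.

**Keywords:** Euclidean quantum field theory, Gaussian domination, stochastic localization, Dyson–Schwinger equations

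## 1 Introduction

Let $0<\varepsilon\le 1\le M$ with $M/(2\varepsilon)\in\mathbb N$. Put $\Lambda=(\varepsilon\mathbb Z/M\mathbb Z)^3$ and $\int_\Lambda=\varepsilon^3\sum_{x\in\Lambda}$. For $\lambda>0$ and $m^2\in\mathbb R$ we study the probability measures

$$
d\nu_{M,\varepsilon}\propto\exp\Big\{-\int_\Lambda\Big[\frac\lambda4\varphi^4+\frac{m^2-3\lambda a+6\lambda^2b}{2}\varphi^2+\frac12|\nabla_\varepsilon\varphi|^2\Big]\Big\}\prod_{x\in\Lambda}d\varphi(x). \tag{1.1}
$$

The renormalization constants are $a=G_1(0)$ and $b=\int_\Lambda G_1(x)^3dx$, where $G_1$ is the kernel of $(1-\Delta_\varepsilon)^{-1}$. They depend only on $M$ and $\varepsilon$.

We regard a lattice field as the periodic distribution $\varphi(f)=\varepsilon^3\sum_{x\in\varepsilon\mathbb Z^3}\varphi(x)f(x)$. An *accumulation point* is a weak limit of $\nu_{M,\varepsilon}$ along a sequence with $M\to\infty$ and $\varepsilon\to0$. A *cylinder function* has the form $F(\varphi)=\Phi(\varphi(f_1),\dots,\varphi(f_n))$, where $f_i\in\mathcal S(\mathbb R^3)$, $\Phi\in C^1$, and $\Phi,\nabla\Phi$ grow at most polynomially. Its gradient is $DF=\sum_i(\partial_i\Phi)f_i$. Fix a real even $\chi\in C_c^\infty(\mathbb R^3)$ with $\chi(0)=1$, and write $\varphi_N=\chi(-i\nabla/N)\varphi$.

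**Theorem 1.1.** *For all $\lambda>0$ and $m^2\in\mathbb R$, the family $(\nu_{M,\varepsilon})$ is tight on $\mathcal S'(\mathbb R^3)$. Each accumulation point $\nu$ has the following properties.*

1. *It is translation invariant, reflection positive and not Gaussian.*
2. *For every $\kappa>0$ there is $\beta>0$ such that*
$$\mathbb E_\nu\exp\big\{\beta\|(1+|\cdot|^2)^{-2}\varphi\|^2_{H^{-1/2-\kappa}}\big\}<\infty. \tag{1.2}$$
3. *With the constants $c_N$ given in (6.1), every cylinder function $F$ and every $f\in\mathcal S(\mathbb R^3)$ satisfy*
$$\mathbb E_\nu\langle DF,f\rangle=\mathbb E_\nu\big[F\,\varphi((m^2-\Delta)f)\big]+\lambda\lim_{N\to\infty}\mathbb E_\nu\Big[F\int(\varphi_N^3-c_N\varphi_N)f\Big]. \tag{1.3}$$
*In particular, the correlation functions of $\nu$ solve the Dyson–Schwinger equations.*

This contains Theorem 1.1 of Gubinelli and Hofmanová [GH]. Their measure with coupling $2\lambda$ and constants $(a/2,b/2)$ is the law of $\varphi/\sqrt2$ under (1.1). They prove (1.2) with a power below $1$ in place of the square. Taking for $\chi$ a Littlewood–Paley cutoff in (1.3) gives their form of the Dyson–Schwinger equations.

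The $\Phi^4_3$ theory was first constructed through phase cell and cluster expansions [GJ, FO, MS]. Sokal [So] proposed a route through the field equation, infrared bounds and correlation inequalities. Brydges, Fröhlich and Sokal [BFS] then gave a famously simple construction by skeleton inequalities, which is confined to the single-phase region.

The proof in [GH] covers all parameters and rests on a paracontrolled energy estimate for the Langevin dynamics. Other approaches include the variational method [BG], the maximum principle [MW], an exponential transform of the dynamics [JP] and the flow equation [DGR]. Peroni and Weber [PW] recently obtained tightness from local bounds on the lattice dynamics, as part of their proof of ergodicity. These arguments first construct a family of renormalized stochastic objects. They then prove a coercive nonlinear estimate to control large fields.

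We need neither step. Gaussian domination [FSS] bounds the moments of the non-constant part of $\varphi$ by those of a free field, whatever the mass. At short distances this settles the large field problem in advance. What remains is a linear estimate in the norms $\max_x\|\cdot\|_{L^p(\mathbb P)}$, together with a bound on one real random variable, the spatial average of $\varphi$.

**Remark 1.2.** We record the origin of the tools and the scope of the result.

1. Gaussian domination is due to Fröhlich, Simon and Spencer [FSS]. Its use as an a priori bound for continuum limits is classical [So]. It holds for arbitrary counterterms, so it carries no information about renormalization. We recall its short proof in Appendix A.
2. Stochastic localization is due to Eldan [E], and we use its description by noisy observations [EM]. It is equivalent to the Polchinski flow [BBD] with the Pauli–Villars cutoff, which Bauerschmidt and Dagallier applied to $\Phi^4_3$ in [BD].
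3. Comparing the effective force with an explicit approximation, and estimating the remainder backwards in scale, is the forward–backward method of [DFG, GM], which grew out of [BG]. This is the closest precedent for Section 4.3. Freezing a drift at an earlier time is a standard device in stochastic sewing [L].
4. What appears to be new is the use of Gaussian domination to close the backward estimate with only the renormalized cube as approximation. So is the way this estimate is then used to bound the constant mode.
5. Beyond its main theorem, [GH] constructs the continuum dynamics and discusses vector and fractional models. We do not treat these. As in [GH], we make no claim about uniqueness or rotation invariance. Stronger tail bounds for $\varphi(f)$ are proved in [HS].

**Plan.** Section 2 fixes notation and Section 3 explains the argument. Section 4 proves the main estimate, tightness and (1.2). Parts 1 and 3 of the theorem are proved in Sections 5 and 6. Appendix A contains the proofs of two standard lemmas.

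## 2 Notation

Write $\langle f,g\rangle=\int_\Lambda fg$ and $\bar\varphi=M^{-3}\int_\Lambda\varphi$. On the lattice, $D$ is the gradient for this inner product and $|x|$ is the distance to $0$ on the torus. We set
$$\hat f(k)=\int_\Lambda f(x)e^{-ikx}dx,\qquad k\in(2\pi/M)\mathbb Z^3\cap(-\pi/\varepsilon,\pi/\varepsilon]^3.$$
The symbol of $-\Delta_\varepsilon$ is $\omega(k)=4\varepsilon^{-2}\sum_i\sin^2(\varepsilon k_i/2)\asymp|k|^2$, and
$$|f|_{-1}^2=M^{-3}\sum_{k\ne0}|\hat f(k)|^2/\omega(k).$$
At most $C(MR)^3$ nonzero frequencies satisfy $|k|\le R$. Summing over dyadic shells gives
$$\Sigma(R):=M^{-3}\sum_{k\ne0}\min(|k|^{-2},R^2|k|^{-4})\lesssim R\qquad(R>0). \tag{2.1}$$

Convolution operators are identified with their kernels, and juxtaposition of operators means composition. For $t\ge1$ let
$$G_t=(t-\Delta_\varepsilon)^{-1},\qquad K_t=G_tG_t,\qquad C_t=\int_1^tK_s\,ds=G_1-G_t,\qquad C_\infty=G_1.$$

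Call $N\in[1,\infty)$ *admissible* if $\chi(\cdot/N)$ is supported in $(-\pi/\varepsilon,\pi/\varepsilon)^3$. Then $\rho$ denotes the operator with symbol $\chi(k/N)$. Let $\theta_N\in\mathcal S(\mathbb R^3)$ have Fourier transform $\chi(\cdot/N)$. By Poisson summation the kernel of $\rho$ is the periodization of $\theta_N$, so $\rho\varphi=\varphi_N$ at lattice points. We also admit $N=\infty$. In that case $\rho$ is the identity and we omit the superscript $N$.

For $t\in[1,\infty]$ define the running constants
$$a^N_t=(\rho\rho C_t)(0),\qquad b^N_t=\int_\Lambda(\rho C_t)(x)^3dx.$$
Let $H_2(z;a)=z^2-a$ and $H_3(z;a)=z^3-3az$. The renormalized cube is
$$O^N=H_3(\rho\varphi;a^N_\infty)+6\lambda b^N_\infty\,\rho\varphi .$$
The gradient of the action in (1.1) is thus $(m^2-\Delta_\varepsilon)\varphi+\lambda O$.

For a random field $Z$ put $\|Z\|_p=\max_x(\mathbb E|Z(x)|^p)^{1/p}$, where always $p<\infty$. These norms satisfy Hölder's inequality and are contracted by conditional expectations. A kernel $J$ acts on them with norm at most $\int_\Lambda|J|$.

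Constants in $\lesssim$ may depend on $\lambda,m^2,\chi,p$ and on the constants $\gamma_q$ of Definition 4.2. They never depend on $M,\varepsilon,N$ or on time parameters, including $T$ below.

**Lemma 2.1.** *Let $1\le t<\infty$, let $N$ be admissible, and put $n=\min(t^{1/2},N)$. Then $tG_t$ and $t^2K_t$ are probability kernels, and*

- (a) $\int_\Lambda|\rho|\lesssim1$ *and* $\int_\Lambda|\rho(x)||x|^{1/2}dx\lesssim N^{-1/2}$;
- (b) $\int_\Lambda|\rho K_t|\lesssim t^{-2}$ *and* $\int_\Lambda|(\rho K_t)(x)||x|^{1/2}dx\lesssim t^{-2}n^{-1/2}$;
- (c) $\max|\rho C_t|+|a^N_t|\lesssim n$ *and* $|b^N_t|\lesssim\log t$;
- (d) $|a^N_t-a_t|+|b^N_t-b_t|\lesssim t/N$.

The proof is in Appendix A.

## 3 Overview of the strategy

This section is only a guide to the proofs.

**Revealing the field.** We observe $t\varphi$ plus a Brownian motion. At time $t$ this gives a regularization $X_t$ of $\varphi$ on the length scale $t^{-1/2}$. By Gaussian domination, $X_t-\bar\varphi$ has size $t^{1/4}$ in every $L^p$. The drift of $X_t$ is essentially $-\lambda K_t\mathbb E_tO$, where $\mathbb E_t$ is the conditional expectation given the observations.

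**The main estimate.** We show that $\mathbb E_tO$ is close to the renormalized cube of $X_t$. By Itô's formula, the difference is an integral over times $s>t$. Only one term of the integrand fails to be integrable by power counting. It is an explicit polynomial of degree five in $X_s$. We switch off the drift between the times $s^{1/3}$ and $s$ and compute the resulting Gaussian expectation. Its divergent part cancels against the derivative of $b_s$.

**The constant mode.** Suppose that $\bar\varphi$ has a large size $L$, and choose $T$ with $T^{0.26}=L$. At time $T$ the constant mode dominates the fluctuations, because $0.26>1/4$. The main estimate still applies, because $0.26$ is close to $1/4$. Hence $\mathbb EO\approx\mathbb E\bar\varphi^3$. In a positive external field this contradicts the field equation.

**The limit.** The same estimate holds for the mollified cubes $O^N$, uniformly in $N$. This gives (1.3), which no Gaussian measure can satisfy.

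## 4 Construction of the measure

### 4.1 Gaussian domination

**Lemma 4.1** ([FSS]). *Let $V$ be a real quartic polynomial with positive leading coefficient, not necessarily even. Under the probability measure proportional to $\exp\{-\int_\Lambda[\frac12|\nabla_\varepsilon\varphi|^2+V(\varphi)]\}d\varphi$,*
$$\mathbb Ee^{\langle\varphi-\bar\varphi,f\rangle}\le e^{|f|_{-1}^2/2}\qquad(f:\Lambda\to\mathbb R).$$
*Consequently $\|\langle\varphi-\bar\varphi,f\rangle\|_p\le C\sqrt p\,|f|_{-1}$ with a universal constant $C$.*

We shall apply the main estimate to two kinds of tilts of $\nu_{M,\varepsilon}$. The following definition covers both.

**Definition 4.2.** Let $\mu\propto e^\Psi\nu_{M,\varepsilon}$ be a probability measure, where $\Psi\in C^1(\mathbb R^\Lambda)$ grows at most linearly and $D\Psi$ at most polynomially. We call $\mu$ *controlled from time $T\ge1$*, with constants $(\gamma_p)$, if under $\mu$, for all $p$ and $f$,
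$$\|\langle\varphi-\bar\varphi,f\rangle\|_p\le\gamma_p|f|_{-1},\qquad\|\bar\varphi\|_p+\|D\Psi\|_p\le\gamma_pT^{0.26}. \tag{4.1}$$

Such a measure is fixed throughout Sections 4.2 and 4.3.

### 4.2 Decomposition in scales

Let $\varphi$ have law $\mu$. Let $B$ be an independent standard Brownian motion in the finite-dimensional space $(\mathbb R^\Lambda,\langle\cdot,\cdot\rangle)$. Set
$$Y_t=t\varphi+B_t\quad(t\ge0),\qquad X_t=G_tY_t\quad(t\ge1).$$
Let $(\mathcal F_t)$ be the filtration generated by $Y$, and let $\mathbb E_t=\mathbb E[\,\cdot\,|\mathcal F_t]$. On a fixed lattice, $X_t\to\varphi$ in every $L^p$ as $t\to\infty$.

**Lemma 4.3.** *There is an $(\mathcal F_t)$-Brownian motion $W$ such that $dX_t=v_t\,dt+G_t\,dW_t$, where*
$$v_t=G_t(\mathbb E_t\varphi-X_t)=-K_t\,\mathbb E_t[\lambda O+m^2\varphi-D\Psi]. \tag{4.2}$$

**Proof.** The process $W_t=Y_t-\int_0^t\mathbb E_s\varphi\,ds$ is a continuous $(\mathcal F_t)$-martingale with the same quadratic variation as $B$. By Lévy's theorem it is a Brownian motion. Since $\partial_tG_t=-G_tG_t$, the equation for $X$ follows with the first formula for $v_t$.

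The bridge $(Y_s-\frac stY_t)_{s\le t}$ is independent of $(\varphi,Y_t)$. So the law of $\varphi$ given $\mathcal F_t$ is proportional to $e^{\langle Y_t,\varphi\rangle-t\langle\varphi,\varphi\rangle/2}\mu(d\varphi)$. The gradient of its density integrates to zero, which reads
$$\mathbb E_t[(t-\Delta_\varepsilon)\varphi+\lambda O+m^2\varphi-D\Psi]=Y_t .$$
Applying $K_t$ gives the second formula. ∎

**Lemma 4.4.** *For $t\ge T$ and all $p$,*
$$\|X_t-\bar\varphi\|_p\lesssim t^{1/4},\qquad\|X_t(x)-X_t(y)\|_p\lesssim t^{1/2}|x-y|^{1/2}, \tag{4.3}$$
$$\|X_t\|_p+\|tG_t\varphi\|_p\lesssim t^{0.26},\qquad\|v_t\|_p\lesssim t^{-0.74}. \tag{4.4}$$

**Proof.** We have $X_t-\bar\varphi=tG_t(\varphi-\bar\varphi)+G_tB_t$. Both $t^2/(\omega(t+\omega)^2)$ and $t/(t+\omega)^2$ are at most $\min(\omega^{-1},t\omega^{-2})$. By (4.1) and the Gaussianity of $B_t$, each of the two summands $Z$ satisfies
$$\|\langle Z,f\rangle\|_p^2\lesssim|\hat f(0)|^2+M^{-3}\sum_{k\ne0}\min(|k|^{-2},t|k|^{-4})|\hat f(k)|^2 .$$
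For $\hat f(k)=e^{-ikx}$ the right side is $1+\Sigma(t^{1/2})$. For $\hat f(k)=e^{-ikx}-e^{-iky}$ it is $\lesssim t|x-y|^2\,\Sigma(|x-y|^{-1})$. Now (2.1) gives (4.3). Adding the bound on $\bar\varphi$ gives the first part of (4.4). The second part follows from $tv_t=\mathbb E_t[tG_t\varphi]-tG_tX_t$. ∎

### 4.3 The main estimate

For admissible $N$ put
$$U^N_t=H_3(\rho X_t;a^N_t)+6\lambda b^N_t\,\rho X_t.$$
On a fixed lattice, $U^N_t\to O^N$ in $L^2$ as $t\to\infty$. We remove the leading part of the drift and measure what is left:
$$w_t=v_t+\lambda K_tH_3(X_t;a_t),\qquad A=1+\sup_{t\ge T}t^{1.6}\|w_t\|_r,\qquad r=\tfrac{40}{19}.$$
On a fixed lattice $\|w_t\|_r$ decays like $t^{-2}$ or faster, by (4.2). Hence $A<\infty$. Our aim is to bound $A$ uniformly. By (4.4), $\|K_tH_3(X_t;a_t)\|_p\lesssim t^{-1.22}$. So for $t\ge T$,
$$\|v_t\|_r\lesssim At^{-1.22},\qquad\|w_t\|_4\lesssim t^{-0.74}. \tag{4.5}$$

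For a field $\phi$ define
$$Q^N_s(\phi)(x)=\int_\Lambda(\rho K_s)(x-y)\Big[H_2(\rho\phi(x);a^N_s)\,H_3(\phi(y);a_s)-6(\rho C_s)(x-y)^2\,\rho\phi(x)\Big]dy. \tag{4.6}$$

**Lemma 4.5.** *Up to the differential of a martingale,*
$$dU^N_s=\big[-3\lambda Q^N_s(X_s)+3H_2(\rho X_s;a^N_s)\,\rho w_s+6\lambda b^N_s\,\rho v_s\big]ds. \tag{4.7}$$

**Proof.** The quadratic variation of $\rho X_s(x)$ has derivative $(\rho\rho K_s)(0)=\partial_sa^N_s$. Also $(\partial_a+\frac12\partial_z^2)H_3=0$. By Itô's formula, the drift of $U^N$ is therefore
$$3H_2(\rho X_s;a^N_s)\,\rho v_s+6\lambda b^N_s\,\rho v_s+6\lambda(\partial_sb^N_s)\,\rho X_s .$$
In the first term insert $v_s=w_s-\lambda K_sH_3(X_s;a_s)$. In the last insert $\partial_sb^N_s=3\int_\Lambda(\rho K_s)(x)(\rho C_s)(x)^2dx$. This gives (4.7). The stochastic integral is a true martingale, since all moments of $X$ are locally bounded in time. ∎

The renormalization takes place in the next lemma.

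**Lemma 4.6.** *For $T\le u\le s$,*
$$\|\mathbb E_uQ^N_s(X_s)\|_2\lesssim A\,s^{-0.96}u^{-0.22}+s^{-1.25}u^{0.55}.$$

**Proof.** *Removing the drift.* Let $\xi=\int_u^sG_\sigma dW_\sigma$ and $\tilde X=X_u+\xi$. The field $\xi$ is centred Gaussian with covariance $C_s-C_u$, and it is independent of $\mathcal F_u$. By (4.4), Lemma 2.1(c) and (4.5),
$$\|X_s\|_p+\|\tilde X\|_p\lesssim s^{0.26},\qquad\|X_s-\tilde X\|_r\le\int_u^s\|v_\sigma\|_r\,d\sigma\lesssim Au^{-0.22}.$$
The bracket in (4.6) is a polynomial in $z_1=\rho\phi(x)$ and $z_2=\phi(y)$. By Lemma 2.1(c), its gradient is $\lesssim(|z_1|+|z_2|+s^{1/4})^4$. Hölder's inequality with $\frac12=\frac1{40}+\frac1r$ and Lemma 2.1(a),(b) give
$$\|Q^N_s(X_s)-Q^N_s(\tilde X)\|_2\lesssim s^{-2}\cdot s^{1.04}\cdot Au^{-0.22}.$$
This is the first term of the claim.

*The Gaussian expectation.* Fix $x,y$ and put
$$z_1=\rho X_u(x),\qquad z_2=X_u(y),\qquad c=(\rho C_s)(x-y),\qquad q=c-(\rho C_u)(x-y).$$
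The variables $\rho\xi(x)$ and $\xi(y)$ have variances $a^N_s-a^N_u$ and $a_s-a_u$, and covariance $q$. By Wick's formula, the $\mathbb E_u$-expectation of the bracket in (4.6) at $\phi=\tilde X$ equals
$$H_2(z_1;a^N_u)H_3(z_2;a_u)+6q\,z_1H_2(z_2;a_u)+6(q^2-c^2)z_1+6q^2(z_2-z_1). \tag{4.8}$$

Let $n=\min(s^{1/2},N)$. Lemma 2.1(c) gives $|q|+|c|\lesssim n$ and $|q-c|\lesssim u^{1/2}$. By (4.4), the first three terms of (4.8) have $L^2$ norm
$$\lesssim u^{1.3}+s^{1/2}u^{0.78}+s^{1/2}u^{0.76}\lesssim s^{0.75}u^{0.55}.$$
Integration against $|(\rho K_s)(x-y)|\,dy$ multiplies this by $s^{-2}$, up to a constant.

By (4.3) and Lemma 2.1(a), the last term of (4.8) has $L^2$ norm $\lesssim n^2u^{1/2}(|x-y|^{1/2}+N^{-1/2})$. By Lemma 2.1(b), it contributes $\lesssim s^{-2}n^{3/2}u^{1/2}\le s^{-1.25}u^{1/2}$. ∎

**Theorem 4.7.** *Let $\mu$ be controlled from time $T$. For all admissible $N$ and all $T\le t\le\tau$,*
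$$\|\mathbb E_t[O^N-U^N_\tau]\|_2\lesssim\tau^{-0.03}+\tau^{-0.25}t^{0.55}.$$

**Proof.** For $s\ge t$, apply Lemma 4.6 with $u=\max(t,s^{1/3})$. Since $\mathbb E_t=\mathbb E_t\mathbb E_u$, we get
$$\|\mathbb E_tQ^N_s(X_s)\|_2\lesssim As^{-1.03}+s^{-1.25}t^{0.55}.$$
By Hölder's inequality, the other two terms in (4.7) have $L^2$ norm
$$\lesssim s^{0.52}\cdot As^{-1.6}+\log s\cdot As^{-1.22}\lesssim As^{-1.03}.$$
Integrate (4.7) over $[\tau,\tau']$, apply $\mathbb E_t$, and let $\tau'\to\infty$. This yields
$$\|\mathbb E_t[O^N-U^N_\tau]\|_2\lesssim A\tau^{-0.03}+\tau^{-0.25}t^{0.55}. \tag{4.9}$$

It remains to show that $A\lesssim1$. By (4.2),
$$w_t=-K_t\,\mathbb E_t\big[\lambda(O-U_t)+6\lambda^2b_tX_t+m^2\varphi-D\Psi\big].$$
For the first term use (4.9) with $N=\infty$ and $\tau=t$, which gives $\|\mathbb E_t[O-U_t]\|_2\lesssim At^{0.3}$. For the others use (4.1), (4.4) and $\|K_t\varphi\|_2\le t^{-2}\|tG_t\varphi\|_2$. We obtain $\|w_t\|_2\lesssim At^{-1.7}$. Since $\frac1r=\frac{0.9}2+\frac{0.1}4$, interpolation with (4.5) gives
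$$\|w_t\|_r\lesssim(At^{-1.7})^{0.9}(t^{-0.74})^{0.1}\le A^{0.9}t^{-1.6}.$$
Thus $A\lesssim A^{0.9}$. As $A$ is finite, $A\lesssim1$. ∎

### 4.4 The constant mode

**Proposition 4.8.** *Under $\nu_{M,\varepsilon}$ we have $\|\bar\varphi\|_p\le C\sqrt p$ for all $p\ge2$, where $C$ depends only on $\lambda$ and $m^2$.*

**Proof.** Let $P(h)=M^{-3}\log\int e^{hM^3\bar\varphi}d\nu_{M,\varepsilon}$. This function is even and convex, with $P(0)=0$. Its derivative $\mathfrak m(h)$ is the mean of $\bar\varphi$ under $\mu_h\propto e^{hM^3\bar\varphi}\nu_{M,\varepsilon}$. Put
$$\Gamma=\sup_{h\ge0}\frac{\mathfrak m(h)}{1+h}.$$
On a fixed lattice $h\,\mathfrak m(h)\le P(2h)\le C_{M,\varepsilon}(1+h^2)$, so $\Gamma<\infty$. We show that $\Gamma\lesssim1$.

Fix $h\ge0$ and work under $\mu_h$. Define $L$ and $T$ by
$$L=T^{0.26}=1+h+\mathfrak m(h+1).$$
Since $M\ge1$, Jensen's inequality gives
$$\mathbb Ee^{\pm\bar\varphi}\le\big(\mathbb Ee^{\pm M^3\bar\varphi}\big)^{1/M^3}=e^{P(h\pm1)-P(h)}\le e^{\mathfrak m(h+1)}.$$
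Hence $\|\bar\varphi\|_p\le C_pL$. Moreover $D\Psi=h$, and Lemma 4.1 applies to $\mu_h$. So $\mu_h$ is controlled from time $T$ with universal constants.

The gradient of the density of $\mu_h$ integrates to zero. With translation invariance this gives $\lambda\mathbb EO(x)=h-m^2\mathfrak m(h)$, so $|\mathbb EO(x)|\lesssim L$. Theorem 4.7 with $t=\tau=T$, Lemma 2.1(c) and (4.3) give, respectively,
$$|\mathbb E[O-U_T](x)|\lesssim T^{0.3},\qquad\|U_T-X_T^3\|_1\lesssim T^{1/2}L,\qquad\|X_T^3-\bar\varphi^3\|_1\lesssim T^{1/4}L^2.$$
Since $T^{1/4}=L^{25/26}$, it follows that $\mathbb E\bar\varphi^3\lesssim L^{77/26}$.

The measure $\nu_{M,\varepsilon}$ is even. So under $\mu_h$, the sign of $\bar\varphi$ has conditional mean $\eta=\tanh(hM^3|\bar\varphi|)\in[0,1]$ given $|\bar\varphi|$. Therefore
$$\mathbb E\bar\varphi^3=\mathbb E[\eta|\bar\varphi|^3]\ge\mathbb E[(\eta|\bar\varphi|)^3]\ge\mathfrak m(h)^3 .$$
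We have shown that $\mathfrak m(h)\lesssim L^{77/78}$. But $L\le(1+h)(1+2\Gamma)$. Hence $\Gamma\lesssim(1+2\Gamma)^{77/78}$, and so $\Gamma\lesssim1$.

Finally, Jensen's inequality gives $\int e^{h\bar\varphi}d\nu_{M,\varepsilon}\le e^{P(h)}\le e^{\Gamma(|h|+h^2/2)}$ for all real $h$. This implies the moment bound. ∎

### 4.5 Tightness and exponential integrability

For $f\in\mathcal S(\mathbb R^3)$, let $\hat f(k)=\int fe^{-ikx}dx$ and $[f]=\sup_k(1+|k|)^4|\hat f(k)|$.

**Theorem 4.9.** *There is $C=C(\lambda,m^2)$ such that for all $p\ge2$, $M$ and $\varepsilon$,*
$$\|\varphi(f)\|_{L^p(\nu_{M,\varepsilon})}\le C\sqrt p\,[f]. \tag{4.10}$$
*The family $(\nu_{M,\varepsilon})$ is tight on $\mathcal S'(\mathbb R^3)$, and every accumulation point satisfies (1.2).*

**Proof.** Let $f^\Lambda(x)=\sum_{j\in\mathbb Z^3}f(x+Mj)$ for $x\in\Lambda$, so that $\varphi(f)=\langle\varphi,f^\Lambda\rangle$. Lemma 4.1 and Proposition 4.8 give
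$$\|\varphi(f)\|_p^2\le Cp\big(|\widehat{f^\Lambda}(0)|^2+|f^\Lambda|_{-1}^2\big). \tag{4.11}$$
By Poisson summation, $\widehat{f^\Lambda}(k)=\sum_j\hat f(k+2\pi j/\varepsilon)$. At lattice frequencies this differs from $\hat f(k)$ by $\lesssim\varepsilon^4[f]$, and hence is $\lesssim(1+|k|)^{-4}[f]$. Now (2.1) gives (4.10).

Let $(e_j)_{j\ge1}$ be the Hermite basis of $L^2(\mathbb R^3)$, ordered by degree. As $[\cdot]$ is a continuous seminorm on $\mathcal S$, we have $[e_j]\lesssim j^l$ for some $l$. By (4.10), the expectation of $\sum_jj^{-2l-2}\varphi(e_j)^2$ is uniformly bounded. The sublevel sets of this sum are compact in $\mathcal S'$, which proves tightness.

The sum defining $|f^\Lambda|^2_{-1}$ is a Riemann sum. By (2.1), the frequencies with $|k|\le\delta$ or $|k|\ge1/\delta$ contribute $\lesssim\delta[f]^2$ for $\delta<1$. So we may pass to the limit in (4.11). Every accumulation point satisfies
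$$\|\varphi(f)\|^2_{L^p(\nu)}\le Cp\Big(|\hat f(0)|^2+\int|\hat f(k)|^2|k|^{-2}dk\Big).$$
Since $\int(1+|k+\xi|)^{-8}|k|^{-2}dk\lesssim(1+|\xi|)^{-2}$, it follows that
$$\|\varphi(fe^{-i\xi\cdot})\|^2_{L^p(\nu)}\le Cp\,[f]^2(1+|\xi|)^{-2}.$$
Integrate this against $(1+|\xi|^2)^{-1/2-\kappa}d\xi$. Minkowski's inequality gives
$$\big\|\,\|f\varphi\|_{H^{-1/2-\kappa}}\big\|_{L^p(\nu)}\le C_\kappa\sqrt p\,[f].$$

Using a smooth partition of unity made of integer translates, write $(1+|\cdot|^2)^{-2}=\sum_{j\in\mathbb Z^3}g_j$ with $[g_j]\lesssim(1+|j|)^{-4}$. Summing over $j$, the norm in (1.2) is at most $C_\kappa\sqrt p$ in $L^p(\nu)$. Expanding the exponential proves (1.2). ∎

By (4.10), each cylinder function is uniformly integrable under the measures $\nu_{M,\varepsilon}$. So its expectation converges along any sequence defining $\nu$.

**Remark 4.10.** In [GH] the extended field is also convolved with a Schwartz approximate identity of width $\varepsilon$. This replaces $f$ by a function $f_\varepsilon$ with $[f_\varepsilon]\lesssim[f]$ and $[f_\varepsilon-f]\to0$. By (4.10), that family is also tight and has the same accumulation points.

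## 5 Osterwalder–Schrader properties and non-Gaussianity

Let $\nu$ be an accumulation point.

### 5.1 Translation invariance

**Proposition 5.1.** *The measure $\nu$ is translation invariant.*

**Proof.** Given $z\in\mathbb R^3$, choose $z_\varepsilon\in\varepsilon\mathbb Z^3$ with $z_\varepsilon\to z$. Under $\nu_{M,\varepsilon}$, the variables $\varphi(f)$ and $\varphi(f(\cdot-z_\varepsilon))$ have the same law. Moreover $[f(\cdot-z_\varepsilon)-f(\cdot-z)]\to0$. By (4.10), $\mathbb E_\nu e^{i\varphi(f)}=\mathbb E_\nu e^{i\varphi(f(\cdot-z))}$ for all $f$. ∎

### 5.2 Reflection positivity

**Proposition 5.2.** *Let $\Theta$ be the reflection in a coordinate plane $\{x_i=0\}$. Let $F$ be a complex cylinder function with test functions in $C_c^\infty(\{x_i>0\})$. Then $\mathbb E_\nu[\overline{F(\Theta\varphi)}F(\varphi)]\ge0$.*

**Proof.** For large $M$, the function $F$ depends only on the sites with $0<x_i<M/2$. Let $\mathcal G$ be generated by the field on the lattice planes $x_i=0$ and $x_i=M/2$. Given $\mathcal G$, the fields on the two open halves of the torus are independent, and their laws are mirror images. The lattice expectation thus equals $\mathbb E\,|\mathbb E[F|\mathcal G]|^2\ge0$. Now pass to the limit. ∎

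### 5.3 Non-Gaussianity

Here we use (1.3). Its proof in Section 6 does not depend on the present section.

**Theorem 5.3.** *The measure $\nu$ is not Gaussian.*

**Proof.** Suppose that it is. Since $\nu$ is even, it is centred. By Proposition 5.1 and the Bochner–Schwartz theorem, there is a tempered positive measure $\varsigma$ such that $\mathbb E_\nu[\varphi(g)\varphi(f)]=\int\hat g\,\overline{\hat f}\,d\varsigma$ for real $f,g\in\mathcal S$.

Fix a real $g\ne0$ and take $F=H_3(\varphi(g);\mathbb E_\nu\varphi(g)^2)$. Then $\mathbb E_\nu DF=0$, and $F$ is orthogonal to all linear functionals of $\varphi$. By Wick's formula,
$$\mathbb E_\nu[F\varphi_N(x)^3]=6\Big(\int\hat g(k)\chi(k/N)e^{ikx}\varsigma(dk)\Big)^3.$$
As $N\to\infty$ this converges boundedly to $6\psi(x)^3$, where $\psi(x)=\int\hat g(k)e^{ikx}\varsigma(dk)$. So (1.3) reduces to $\lambda\int\psi^3f=0$ for all $f$.

Hence $\psi=0$, and $\mathbb E_\nu\varphi(g)^2=\int\psi g=0$. Now (1.3) with $F=\varphi(g)$ and $f=g$ gives $\int g^2=0$, a contradiction. ∎

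## 6 Integration by parts and the Dyson–Schwinger equations

### 6.1 Comparison of the cubes

**Proposition 6.1.** *For every cylinder function $F$ there is a constant $C_F$ such that, for all $M,\varepsilon$ and all admissible $N<\infty$,*
$$\max_x\big|\mathbb E_{\nu_{M,\varepsilon}}[F\,(O^N-O)(x)]\big|\le C_FN^{-0.006}.$$

**Proof.** Let $F_0=C(1+\sum_i\varphi(f_i)^2)^l$ with $C$ and $l$ large. Writing $F=(F+F_0)-F_0$, we may assume that $F\ge1$.

Take $\Psi=\log F$. The density of $\mu\propto F\nu_{M,\varepsilon}$ with respect to $\nu_{M,\varepsilon}$ is at most $F$. By (4.10), it is bounded in $L^2(\nu_{M,\varepsilon})$ uniformly in $M,\varepsilon$. Also $|D\Psi|\le\sum_i|\partial_i\Phi||f_i^\Lambda|$, and the $f_i^\Lambda$ are uniformly bounded. We now use the Cauchy–Schwarz inequality with Lemma 4.1, Proposition 4.8 and (4.10). It shows that $\mu$ is controlled from time $1$, with constants depending only on $F,\lambda,m^2$.

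Apply Theorem 4.7 with $t=1$, both for $N$ and for $\infty$. For every $\tau\ge1$,
$$|\mathbb E_\mu(O^N-O)(x)|\lesssim\tau^{-0.03}+\|U^N_\tau-U_\tau\|_1 .$$
By (4.3) and Lemma 2.1(a), $\|\rho X_\tau-X_\tau\|_2\lesssim\tau^{1/2}N^{-1/2}$. Together with (4.4) and Lemma 2.1(c),(d), this gives $\|U^N_\tau-U_\tau\|_1\lesssim\tau^2N^{-1/2}$. Choose $\tau=N^{1/5}$ and multiply by $\mathbb E_{\nu_{M,\varepsilon}}F\lesssim1$. ∎

### 6.2 Passage to the limit

For fixed $N<\infty$, the constants $a^N_\infty$ and $b^N_\infty$ are Riemann sums over bounded sets of frequencies. Put $g_N(k)=\chi(k/N)/(1+|k|^2)$. As $M\to\infty$ and $\varepsilon\to0$, the number $c^\Lambda_N=3a^N_\infty-6\lambda b^N_\infty$ converges to
$$c_N=3\int\chi(k/N)g_N(k)\frac{dk}{(2\pi)^3}-6\lambda\iint g_N(k)g_N(l)g_N(k+l)\frac{dk\,dl}{(2\pi)^6}. \tag{6.1}$$

**Theorem 6.2.** *Every accumulation point $\nu$ satisfies (1.3).*

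**Proof.** Fix $N<\infty$, which is admissible for small $\varepsilon$. For $x\in\mathbb R^3$ let
$$J_{M,\varepsilon}(x)=\mathbb E_{\nu_{M,\varepsilon}}\big[F\,(\varphi_N(x)^3-c^\Lambda_N\varphi_N(x))\big].$$
At lattice points this is the expectation of $F\,O^N(x)$. Integrate by parts in (1.1) in the direction $f^\Lambda$, and replace $O$ by $O^N$ using Proposition 6.1. We find
$$\Big|\mathbb E_{\nu_{M,\varepsilon}}\Big[\sum_i\partial_i\Phi\,\langle f_i^\Lambda,f^\Lambda\rangle-F\,\varphi((m^2-\Delta_\varepsilon)f)\Big]-\lambda\varepsilon^3\sum_{x\in\varepsilon\mathbb Z^3}f(x)J_{M,\varepsilon}(x)\Big|\le C_{F,f}N^{-0.006}.$$

We pass to the limit along the sequence defining $\nu$. We have $\langle f_i^\Lambda,f^\Lambda\rangle\to\int f_if$ and $[\Delta_\varepsilon f-\Delta f]\to0$. So the first expectation converges by (4.10).

Next, $\varphi_N(x)=\varphi(\theta_N(x-\cdot))$. The seminorm $[\theta_N(x-\cdot)]$ does not depend on $x$, and $[\theta_N(x-\cdot)-\theta_N(y-\cdot)]\le C_N|x-y|$. By (4.10), the functions $J_{M,\varepsilon}$ are uniformly bounded and uniformly Lipschitz. They converge pointwise to $\mathbb E_\nu[F(\varphi_N^3-c_N\varphi_N)(x)]$. Hence the Riemann sums converge, and
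$$\Big|\mathbb E_\nu\big[\langle DF,f\rangle-F\,\varphi((m^2-\Delta)f)\big]-\lambda\,\mathbb E_\nu\Big[F\int(\varphi_N^3-c_N\varphi_N)f\Big]\Big|\le C_{F,f}N^{-0.006}.$$
Letting $N\to\infty$ proves both the existence of the limit in (1.3) and the identity. ∎

Taking $F=\varphi(f_1)\cdots\varphi(f_n)$ gives the Dyson–Schwinger hierarchy.

**Corollary 6.3.** *For every $n\ge1$, when tested against products of Schwartz functions of $x,x_1,\dots,x_n$,*
$$
\begin{aligned}
\sum_{i=1}^n\delta(x-x_i)\,\mathbb E_\nu\prod_{j\ne i}\varphi(x_j)
&=(m^2-\Delta_x)\,\mathbb E_\nu\Big[\varphi(x)\prod_{j=1}^n\varphi(x_j)\Big]\\
&\quad+\lambda\lim_{N\to\infty}\mathbb E_\nu\Big[(\varphi_N^3-c_N\varphi_N)(x)\prod_{j=1}^n\varphi(x_j)\Big].
\end{aligned}
$$

This completes the proof of Theorem 1.1.

## Appendix A. Technical results

### A.1 Proof of Lemma 2.1

We have $G_t=\int_0^\infty e^{-ts}e^{s\Delta_\varepsilon}ds$ and $K_t=\int_0^\infty se^{-ts}e^{s\Delta_\varepsilon}ds$. The heat kernel $e^{s\Delta_\varepsilon}$ is a probability kernel with second moment at most $6s$. So $tG_t$ and $t^2K_t$ are probability kernels, and $\int_\Lambda K_t(x)|x|^{1/2}dx\lesssim t^{-9/4}$.

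(a) The case $N=\infty$ is trivial. Otherwise $\rho$ is the periodization of $N^3\theta_1(N\cdot)$, where $\theta_1$ is a Schwartz function. Admissibility gives $\varepsilon N\lesssim1$, and both bounds follow.

(b) Combine (a), the bounds on $K_t$, and $|x+y|^{1/2}\le|x|^{1/2}+|y|^{1/2}$.

(c) The symbols satisfy
$$0\le\hat C_t=\frac{t-1}{(1+\omega)(t+\omega)}\le\min(1,\omega^{-1},t\omega^{-2}),\qquad|\chi(k/N)|\lesssim\min(1,N^2|k|^{-2}).$$
By Fourier inversion, $\max|\rho C_t|+|a^N_t|\lesssim1+\Sigma(n)\lesssim n$. With (b), this gives $|\partial_tb^N_t|\lesssim t^{-2}n^2\le t^{-1}$. Since $b^N_1=0$, we get $|b^N_t|\lesssim\log t$.

(d) Let $N<\infty$. As $\chi$ is even, $|\chi(k/N)^j-1|\lesssim\min(1,|k|^2/N^2)$ for $j=1,2$. Hence
$$\max|\rho C_t-C_t|+|a^N_t-a_t|\lesssim tN^{-2}\Sigma(N)\lesssim t/N.$$
By Parseval's identity, $\int_\Lambda[C_t(x)^2+(\rho C_t)(x)^2]dx\lesssim1+\Sigma(1)\lesssim1$. The bound on $b^N_t-b_t$ follows by factoring the difference of cubes. ∎

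### A.2 Proof of Lemma 4.1

This is the standard reflection argument; see [FV, Chapter 10]. For $u:\Lambda\to\mathbb R$ let
$$Z(u)=\int\exp\Big\{-\int_\Lambda\Big[\tfrac12|\nabla_\varepsilon(\varphi-u)|^2+V(\varphi)\Big]\Big\}d\varphi .$$
The function $Z$ is continuous, is unchanged by adding a constant to $u$, and tends to $0$ as $\nabla_\varepsilon u\to\infty$. So it attains its maximum. Choose a maximizer $u$ with the fewest bonds $xy$ on which $u(x)\ne u(y)$.

Suppose that such a bond exists. Cut the torus into two equal halves along the plane bisecting this bond and the opposite plane. This is possible because $M/\varepsilon$ is even. Let $u^+$ and $u^-$ be the reflection symmetric functions that agree with $u$ on the first and on the second half, respectively.

Each cut bond couples the two halves through the positive definite kernel $e^{-\varepsilon(z-z')^2/2}$ in the variables $\varphi-u$. The Cauchy–Schwarz inequality therefore gives $Z(u)^2\le Z(u^+)Z(u^-)$. So both $u^\pm$ are maximizers. One of them has fewer bonds with unequal values than $u$, a contradiction.

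Thus $Z(u)\le Z(0)$ for all $u$. Choose $u$ with $-\Delta_\varepsilon u=f-\bar f$ and expand the square. This gives $\mathbb Ee^{\langle\varphi-\bar\varphi,f\rangle}\le e^{|f|^2_{-1}/2}$. Applying it to all multiples of $f$ gives the moment bound. ∎

## References

- [BG] N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020). arXiv:1805.10814.
- [BBD] R. Bauerschmidt, T. Bodineau, B. Dagallier, *Stochastic dynamics and the Polchinski equation: an introduction*, Probab. Surv. 21 (2024). arXiv:2307.07619.
- [BD] R. Bauerschmidt, B. Dagallier, *Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures*, Comm. Pure Appl. Math. 77 (2024). arXiv:2202.02295.
- [BFS] D. Brydges, J. Fröhlich, A. Sokal, *A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories*, Comm. Math. Phys. 91 (1983), 141–186.
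- [DFG] F. De Vecchi, L. Fresta, M. Gubinelli, *A stochastic analysis of subcritical Euclidean fermionic field theories*. arXiv:2210.15047.
- [DGR] P. Duch, M. Gubinelli, P. Rinaldi, *Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime*. arXiv:2303.18112.
- [EM] A. El Alaoui, A. Montanari, *An information-theoretic view of stochastic localization*, IEEE Trans. Inform. Theory 68 (2022).
- [E] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).
- [FO] J. Feldman, K. Osterwalder, *The Wightman axioms and the mass gap for weakly coupled $(\phi^4)_3$ quantum field theories*, Ann. Physics 97 (1976).
- [FV] S. Friedli, Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.
- [FSS] J. Fröhlich, B. Simon, T. Spencer, *Infrared bounds, phase transitions and continuous symmetry breaking*, Comm. Math. Phys. 50 (1976), 79–95.
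- [GJ] J. Glimm, A. Jaffe, *Positivity of the $\phi^4_3$ Hamiltonian*, Fortschr. Phys. 21 (1973).
- [GH] M. Gubinelli, M. Hofmanová, *A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory*, Comm. Math. Phys. 384 (2021). arXiv:1810.01700.
- [GM] M. Gubinelli, S.-J. Meyer, *The FBSDE approach to sine-Gordon up to $6\pi$*. arXiv:2401.13648.
- [HS] M. Hairer, R. Steele, *The $\Phi^4_3$ measure has sub-Gaussian tails*, J. Stat. Phys. 186 (2022). arXiv:2102.11685.
- [JP] A. Jagannath, N. Perkowski, *A simple construction of the dynamical $\Phi^4_3$ model*, Trans. Amer. Math. Soc. 376 (2023).
- [L] K. Lê, *A stochastic sewing lemma and applications*, Electron. J. Probab. 25 (2020).
- [MS] J. Magnen, R. Sénéor, *The infinite volume limit of the $\varphi^4_3$ model*, Ann. Inst. H. Poincaré A 24 (1976), 95–159.
- [MW] A. Moinat, H. Weber, *Space-time localisation for the dynamic $\Phi^4_3$ model*, Comm. Pure Appl. Math. 73 (2020).
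- [PW] J. Peroni, H. Weber, *Ergodicity of the infinite-volume $\Phi^4_3$ dynamics up to the critical temperature*. arXiv:2612.37339.
- [So] A. Sokal, *An alternate constructive approach to the $\varphi^4_3$ quantum field theory, and a possible destructive approach to $\varphi^4_4$*, Ann. Inst. H. Poincaré A 37 (1982), 317–398.
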